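\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Tu}{\mathcal{T}}
\DeclareMathOperator{\Av}{Av}
\allowdisplaybreaks

\begin{document}

\title[Mahler measure and dimension]{The Mahler measure of an irreducible polynomial tends to infinity with its dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Boyd asked in 1981 whether the Mahler measure of an irreducible integer polynomial tends to infinity with the dimension of its Newton polytope. We show that it does. In dimension $n$ the logarithmic measure is at least $c\log n/\log\log n$, whatever the degree. This is optimal up to the factor $\log\log n$.

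The proof cuts the hypersurface down to a plane curve with an almost circular Newton polygon. The arithmetic Hodge index theorem bounds a Dirichlet energy of this curve by the Mahler measure, and a multiscale argument shows that the energy and the measure cannot both be small.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Kronecker, a monic integer polynomial with all its roots on the unit circle is a product of cyclotomic polynomials. Lehmer's problem asks for a quantitative form of this fact which does not depend on the degree. The same question lies behind the work of Dubbini and Monge \cite{DM} on Kronecker's approximation theorem. They use the Mahler measure to estimate how far the solutions of a linear recurrence are from being dense modulo $1$. They relate this to entropy, and observe that a suitable estimate uniform in the recurrence would solve Lehmer's problem.

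We take up the question of uniformity for recurrences in many variables. There one expects more than a gap: the measure should grow with the number of variables. This is what we prove. The statements need three definitions.

\subsection{Mahler measure}
The logarithmic Mahler measure $m(R)$ of a nonzero Laurent polynomial $R$ in $n$ variables is the mean of $\log|R|$ on the unit torus. It is additive, and nonnegative for integer polynomials. For these it equals the entropy of the shift action of $\Z^n$ on the group of arrays $\Z^n\to\R/\Z$ which satisfy the recurrence with characteristic polynomial $R$ \cite{LSW}.

\subsection{Newton polytope}
The \emph{dimension} of $R$ is that of its Newton polytope. It is the least number of monomials in which $R$ can be written as a Laurent polynomial, up to a monomial factor.

A polynomial in two variables is \emph{$\epsilon$-round} if its Newton polygon lies between the dilates of an ellipse, about its centre, by $1-\epsilon$ and $1+\epsilon$. We then apply to the exponents an affine map taking this ellipse to the unit disc, and regard $R$ as an exponential sum
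\[
R(z)=\sum_{a\in\mathcal A}c_a e^{-ia\cdot z},\qquad z=x+iv\in\C^2,\quad c_a\ne0 .
\]
The set $\mathcal A$ lies in a translate of a lattice $\Lambda^*$, the image of $\Z^2$. Let $\Lambda$ be the lattice of common periods of the functions $e^{ik\cdot x}$, $k\in\Lambda^*$, and let $\T=\R^2/\Lambda$. Then $\C^2/\Lambda=\T\times\R^2$ is the torus $(\C^\times)^2$. The support function $h(v)=\max_{a\in\mathcal A}a\cdot v$ satisfies
\begin{equation}\label{round}
\bigl|h(v)-|v|\bigr|\le\epsilon|v| .
\end{equation}

\subsection{Energy}
Let $R$ be $\epsilon$-round, with $\epsilon\le1/100$. Let $S$ be the area measure of the curve $R=0$ in $\C^2/\Lambda$, counted with multiplicity and divided by the area of $\T$. Call $p\in\R^2$ \emph{admissible} if it is a real multiple of a vector of $\Lambda$ and $h(p)+h(-p)=2$. Averaging over $x\in\T$ the zeros of $R$ on the cosets $x+\C p$, and normalizing, we get a probability measure $\mu_p$. Put
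\[
\En(p,p')=\sup_{\Phi\in C_c^\infty(\T\times\R^2)}
\frac{\bigl|\int\Phi\,d(\mu_p-\mu_{p'})\bigr|^2}{\int|\nabla\Phi|^2\,dS}.
\]
For $d$ modulo $36$, fix an admissible vector $p_d$ whose argument is within one degree of $10d$ degrees. These choices depend only on $\mathcal A$ and $\Lambda$. The \emph{energy} of $R$ is $\En(R)=\sum_d\En(p_d,p_{d+6})\in[0,\infty]$.

\subsection{Main results}
Throughout, $c$ and $C$ denote positive absolute constants, which may change from line to line.

\begin{teo}\label{teo1}
There is an absolute constant $n_0$ such that every irreducible Laurent polynomial $R$ with integer coefficients and of dimension $n\ge n_0$ satisfies
\[
m(R)\ge c\,\frac{\log n}{\log\log n}.
\]
\end{teo}

This answers the question posed by Boyd at the end of \cite{Boyd}; see also \cite[\S9]{Smyth}. Irreducibility is needed, as $\prod_i(1-x_i)$ shows. The bound is optimal up to $\log\log n$, since $m(1+x_1+\dots+x_n)\le\frac12\log(n+1)$ by Parseval's identity.

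The closest earlier results descend from Dobrowolski's theorem \cite{Dob}. Amoroso and David \cite{AD} bound $m(R)$ from below by a negative power of the logarithm of the degree. Amoroso \cite{Am} obtains a positive constant when the degree is at most doubly exponential in $n$. Neither bound tends to infinity with $n$. Theorem \ref{teo1} has no condition on the degree, and it covers reciprocal polynomials. It gives no information on Lehmer's problem in one variable.

Since $m$ is additive and nonnegative, we get at once:

\begin{corollary}
If a nonzero integer recurrence on $\Z^n$ has entropy at most $T$, with $T\ge2$, then every irreducible factor of its characteristic polynomial has dimension at most $\exp(CT\log T)$.
\end{corollary}

The growth is already visible in two variables.

\begin{teo}\label{teo2}
Let $R$ be an irreducible integer Laurent polynomial in two variables. If $R$ is $\epsilon$-round and $\epsilon>0$ is smaller than an absolute constant, then
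\[
m(R)\ge c\,\frac{\log(1/\epsilon)}{\log\log(1/\epsilon)}.
\]
\end{teo}

Both theorems rest on an inequality for complex polynomials.

\begin{teo}\label{teo3}
Let $J$ be an integer larger than an absolute constant. Let $R$ be an $8^{-J}$-round complex polynomial whose coefficients at the vertices of the Newton polygon have modulus at least $1$. Then
\[
\En(R)+\bigl(m(R)+1\bigr)\log J\ge cJ .
\]
\end{teo}

The idea is as follows. Far from the unit torus the curve is sparse, so $\log|R|$ has to fluctuate there. If $m(R)$ is small, these fluctuations are carried back to the unit torus with little loss. There they contribute a fixed amount of energy at most of $J$ dyadic scales.

Arithmetic enters only in Section \ref{sec:hodge}, where the energy is bounded by the measure. The Hodge index theorem was first applied to curves in tori by Zhang \cite{Zh}, and perturbing a metric by a test function is the method of Szpiro, Ullmo and Zhang \cite{SUZ}. The topological argument which produces a round projection in Section \ref{sec:final} is a version of Gromov's proof of Dvoretzky's theorem for planes, reported by Milman \cite{Mi}.

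\section{Preliminaries}

In this section and the next, $R$ is as in Theorem \ref{teo3}. We write $\epsilon=8^{-J}$, $m=m(R)$ and $\En=\En(R)$. The symbol $\E$ is the mean over $x\in\T$, and $L^p$ norms of functions on $\T$ refer to it. Put
\[
\psi_v(x)=\log|R(x+iv)|,\qquad D(v)=\E\psi_v-h(v).
\]
The map $v\mapsto\psi_v$ is continuous into $L^1(\T)$, and $\E\psi_v$ is the Ronkin function of $R$. For $v\in\R^2$ let
\[
P_vf(x)=\int_\R f(x+sv)\,\frac{ds}{\pi(1+s^2)} .
\]
This is the Fourier multiplier with symbol $e^{-|k\cdot v|}$. Define $G(v,v')$ by
\begin{equation}\label{poisson}
\psi_{v+v'}=P_{v'}\psi_v+h(v')-G(v,v').
\end{equation}

\begin{lemma}\label{lem:basic}
We have $G(v,v')\ge0$ and $0\le D\le m=D(0)$, and $D$ is nonincreasing on rays from the origin. If $v$ and $v'$ make an angle $\alpha$, then
\begin{equation}\label{meanG}
\E G(v,v')\le D(v)-D(v+v')+\tfrac12|v|\alpha^2+2\epsilon(|v|+|v'|).
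\end{equation}
\end{lemma}

\begin{proof}
The function $\zeta\mapsto e^{ih(v')\zeta}R(x+iv+\zeta v')$ is bounded and holomorphic in the upper half-plane. The Poisson--Jensen inequality at $\zeta=i$ gives $G\ge0$. Taking means in \eqref{poisson},
\[
\E G(v,v')=D(v)-D(v+v')+h(v)+h(v')-h(v+v').
\]
This gives the monotonicity of $D$. It also gives \eqref{meanG}, by \eqref{round} and the inequality $|v+v'|\ge|v'|+|v|\cos\alpha$. Finally, the Mahler measure of a polynomial is at least the modulus of each vertex coefficient. So $\E\psi_v\ge\log|c_a|+a\cdot v$ for every vertex $a$, and $D\ge0$.
\end{proof}

By the Poincar\'e--Lelong formula,
\[
\int\Phi\,dS=\frac1{2\pi}\int_{\R^2}\E[\psi_v\,\Delta\Phi(\cdot,v)]\,dv,\qquad
\int\Phi\,d\mu_p=\frac12\int_\R\E[\psi_{tp}\,\Delta_p\Phi(\cdot,tp)]\,dt .
\]
Here $\Delta$ is the Laplacian in $(x,v)$, and $\Delta_p=(p\cdot\nabla_x)^2+(p\cdot\nabla_v)^2$. For $b\ne0$ we have
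\begin{equation}\label{fund}
(\partial_t^2-b^2)\,e^{-|b||t|}=-2|b|\,\delta_0 .
\end{equation}
Consequently, for $k\in\Lambda^*$ with $k\cdot p\ne0$,
\begin{equation}\label{mup}
\int e^{ik\cdot x}e^{-|k\cdot v|}\,d\mu_p=-|k\cdot p|\;\E[\psi_0\,e^{ik\cdot x}].
\end{equation}

We now define the quantities which measure the fluctuation of $\psi_0$. For $j\ge0$, let $A_j$ be the supremum of $|\E[\psi_0F]|$ over the trigonometric polynomials $F$ with frequencies in $2^{-j-1}\le|k|\le2^{-j+1}$ and with
\begin{equation}\label{adm}
\|F\|_\infty\le1,\qquad\|F\|_2^2\le2^{-j}.
\end{equation}
Each $A_j$ is finite, and $A_j=0$ for large $j$. Put
\[
B_j=\sum_{\nu\ge0}2^{-\nu/4}A_{j+\nu}.
\]
We fix a smooth function $\varphi$, supported in $[1/2,2]$, with $\sum_{\nu\in\Z}\varphi(2^\nu t)=1$ for $t>0$. Whenever an index $j$ is under discussion, $K$ stands for $2^j$.

\section{Proof of Theorem \ref{teo3}}

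We may assume $\En<\infty$. We bound $\sum_{j<J}B_j$ from above by the energy, and then from below.

\subsection{Estimate from the energy}

\begin{prop}\label{prop:upper}
For every $\tau>0$ smaller than an absolute constant,
\[
\sum_{0\le j<J}B_j\le C\tau J+C\En/\tau .
\]
\end{prop}

To estimate Dirichlet integrals we need to know that the area of the curve does not concentrate. Fix a function $\omega$ on $\R^2$ of integral $1$, with Fourier transform supported in the unit disc, such that
\[
\omega(y)\asymp(1+|y|)^{-3},\qquad|\nabla^2\omega|\le C\omega .
\]
A multiple of the convolution of $(1+|y|)^{-3}$ with a nonnegative band-limited Schwartz function will do. Put $\omega_K(y)=K^{-2}\omega(y/K)$.

\begin{lemma}\label{lem:mass}
Let $V:\T\to[0,1]$ satisfy $\E V\le1/K$, and let $W=\omega_K*V$. Then for all $r>0$,
\[
\int_{|v|\le r}W(x)\,dS\le C(1+B_j)\,\frac rK\Bigl(1+\frac rK\Bigr)^3 .
\]
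\end{lemma}

\begin{proof}
Write $B=1+B_j$, $\Psi(v)=\E[W\psi_v]$ and $\Gamma(v)=\E[W\,G(0,v)]\in[0,m]$. Decompose $W=\E W+\sum_{\nu\ge0}W_\nu$ with the multipliers $\varphi(2^\nu K|k|)$. Then $W_\nu/(C2^{\nu/2})$ satisfies \eqref{adm} at the index $j+\nu$.

Let $|v|\le K$ and let $p$ be a unit vector. By Bernstein's inequality, the operators $P_v-1$ and $P_v\partial_p^2$ multiply the $L^2$ and $L^\infty$ norms of $W_\nu$ by at most $C2^{-3\nu/4}$ and $C4^{-\nu}K^{-2}$ respectively. We insert \eqref{poisson}, and use $h(v)\E W\le2$ and $|\partial_p^2W|\le CK^{-2}W$. This gives
\begin{equation}\label{two}
|\Psi(v)-\Psi(0)+\Gamma(v)|\le CB,\qquad
\bigl|\E[\psi_v\,\partial_p^2W]\bigr|\le CK^{-2}\bigl(B+\Gamma(v)\bigr).
\end{equation}

Since $\log|R|$ is plurisubharmonic, $\partial_p^2\Psi+\E[\psi_v\partial_p^2W]\ge0$ as a distribution in $v$. Let $c_0$ be a small constant and let $\Gamma^*$ be the supremum of $\Gamma$ on the disc $|v|\le2c_0K$. By \eqref{two}, for an absolute constant $C_1$ the function
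\[
\tilde\Psi(v)=\Psi(v)+C_1K^{-2}(B+\Gamma^*)|v|^2
\]
is convex on this disc, and $\Delta\tilde\Psi\ge\Delta\Psi+\E[\psi_v\Delta W]$ there. The inequality $2\tilde\Psi(0)\le\tilde\Psi(v)+\tilde\Psi(-v)$ and \eqref{two} give
\[
\Gamma^*\le CB+8C_1c_0^2(B+\Gamma^*).
\]
We fix $c_0$ with $8C_1c_0^2\le1/2$. Then $\Gamma^*\le CB$, so $\tilde\Psi$ has oscillation at most $CB$ on the disc. Being convex, it has Lipschitz constant at most $CB/K$ on $|v|\le\frac32c_0K$. For $r\le c_0K$ it follows that
\[
2\pi\int_{|v|\le r}W\,dS\le\int_{|v|\le r}\Delta\tilde\Psi\le CB\,r/K .
\]

For $r>c_0K$, let $K'=2^{j'}$ be the least power of $2$ with $r\le c_0K'$. We have $\omega_K\le C(K'/K)^2\omega_{K'}$ and $B_{j'}\le(K'/K)^{1/4}B_j$. Applying the case already proved to $(K/K')V$ at the index $j'$, we get the bound $CB(r/K)^4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
Let $F$ be as in the definition of $A_j$. Take a smooth partition of unity $\sum_d\Sigma_d(k)=1$, homogeneous of degree $0$, with $\Sigma_d$ supported where the argument of $k$ is within ten degrees of $10d$ degrees. Let $F_d$ be the image of $F$ under the multiplier $\Sigma_d$.

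Fix $d$, and put $p=p_d$, $p'=p_{d+6}$. On the support of $\Sigma_d$, each of $k\cdot p$, $k\cdot p'$ and $k\cdot(p-p')$ is at least $|k|/4$. Writing $v=tp+t'p'$, define
\[
\Phi(x,v)=\sum_k\frac{\Sigma_d(k)\hat F(k)}{k\cdot(p'-p)}\,e^{ik\cdot x}\,e^{-|t|\,k\cdot p-|t'|\,k\cdot p'} .
\]
The measures $\mu_p$ and $\mu_{p'}$ are supported on $t'=0$ and $t=0$. So \eqref{mup} gives
\[
\int\Phi\,d(\mu_p-\mu_{p'})=\E[\psi_0F_d].
\]
Where $tt'\neq0$, the function $\Phi/K$ and the first derivatives of $\Phi$ are obtained from $F$ by multipliers which are smooth at the scale $1/K$. Their kernels are bounded by $Ce^{-c|v|/K}\omega_K$. Hence
\begin{equation}\label{grad}
|\nabla\Phi|^2+K^{-2}|\Phi|^2\le Ce^{-c|v|/K}\,W,\qquad W=\omega_K*|F|^2 .
\end{equation}

By the definition of $\En(p,p')$ and the Riesz representation theorem, there is a vector field $\xi$ with $\int|\xi|^2dS\le\En(p,p')$ such that
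\[
\int\Phi_0\,d(\mu_p-\mu_{p'})=\int\nabla\Phi_0\cdot\xi\,dS\qquad\text{for all }\Phi_0\in C_c^\infty .
\]
It depends neither on $j$ nor on $F$. The function $\Phi$ is Lipschitz, and mollifying and truncating it preserves \eqref{grad} up to a constant. Therefore
\[
|\E[\psi_0F_d]|\le C\int e^{-c|v|/K}\,W^{1/2}\,|\xi|\,dS .
\]

For $\ell\in\Z$, let $\En_\ell$ be the integral of $|\xi|^2dS$ over $2^{\ell-1}<|v|\le2^\ell$, summed over $d$. The set $v=0$ has $S$-measure zero. We apply the Cauchy--Schwarz inequality on each shell, and Lemma \ref{lem:mass} with $V=|F|^2$. This gives
\[
A_j\le C\beta_j\sqrt{1+B_j},\qquad\beta_j=\sum_\ell2^{-|\ell-j|/2}\En_\ell^{1/2}.
\]
By Young's inequality $\sum_j\beta_j^2\le C\En$. Also $A_j\le\tau(1+B_j)+C\beta_j^2/\tau$.

Let $\rho_j=\min(1,2^{(J-j)/8})$, so that $\rho_j\le2^{\nu/8}\rho_{j+\nu}$. Then
\[
\sum_{j\ge0}\rho_jB_j\le C\sum_{j\ge0}\rho_jA_j\le C\tau J+C\tau\sum_{j\ge0}\rho_jB_j+C\En/\tau .
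\]
All the sums are finite, and for small $\tau$ the middle term is absorbed on the left.
\end{proof}

\subsection{Estimate far from the unit torus}
We leave the unit torus along a random path. Let $\theta_*$ and $\vartheta$ be independent and uniform in $[0,2\pi)$, and let $\Av$ denote the average over them. Let $\vartheta_\ell$ be $\vartheta$ rounded down to a multiple of $2\pi2^{-\ell}/J$.

Put $\theta=\theta_*+\vartheta$, and let $u,w$ be the unit vectors with arguments $\theta$ and $\theta+\pi/2$. Define $u_\ell,w_\ell$ in the same way from $\theta_*+\vartheta_\ell$. For $\ell\ge0$ put
\[
v_\ell=4^\ell u_\ell,\qquad G_\ell=G(v_{\ell-1},\,v_\ell-v_{\ell-1}),\qquad\gamma_\ell=\E G_\ell ,
\]
where $v_{-1}=0$. The point of the rounding is that $G_\ell$ depends only on $(\theta_*,\vartheta_\ell)$. The path turns by an angle at most $C2^{-\ell}/J$ at step $\ell$. So \eqref{meanG} telescopes to give, for large $J$,
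\begin{equation}\label{total}
\sum_{0\le\ell<J}\gamma_\ell\le m+1 .
\end{equation}
Iterating \eqref{poisson}, we find
\begin{equation}\label{iter}
\psi_{v_j}=\text{const}+Q_{-1,j}\psi_0-\sum_{\ell=0}^jQ_{\ell,j}G_\ell,\qquad
Q_{\ell,j}=\prod_{\ell<\ell'\le j}P_{v_{\ell'}-v_{\ell'-1}} .
\end{equation}

Fix even nonnegative functions $\eta$ and $\chi$ on $\R$, of integral $1$. We take $\eta$ to be Schwartz with $\hat\eta$ supported in $[-\frac12,\frac12]$, and $\chi$ to be smooth and supported in $[-1,1]$. For small $\delta>0$ let $M_j$ be the multiplier with symbol
\[
M_j(k)=2K|k\cdot w|\;\hat\eta(K\,k\cdot w)\;\chi\Bigl(\frac{K\,k\cdot u}{\delta\,k\cdot w}\Bigr),
\]
understood to be $0$ when $k\cdot w=0$. We measure functions on $\T$ by $\langle f\rangle=\E\min(1,|f|)$. This is subadditive, and $\langle f\rangle\le\|f\|_1$.

\begin{lemma}\label{lem:far}
There is an absolute constant $\delta>0$ for which
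\[
\sum_{0\le j<J}\Av\langle M_j\psi_{v_j}\rangle\ge cJ-Cm .
\]
\end{lemma}

\begin{proof}
In this proof $C$ does not depend on $\delta$, and $J$ is large in terms of $\delta$. Put $r=K^2/\delta$, so that $\epsilon r\le\delta^2$, and let
\[
g_j=\frac1K\int_{-2K}^{2K}\E G(v_j,\,ru+tw)\,dt .
\]
The angle between $v_j$ and $ru+tw$ is at most $3\delta/K$. Also $|v_j+ru+tw|\le4^{j+b}$, for an integer $b$ depending only on $\delta$. Let $\bar D(\rho)$ be the mean of $D$ on the circle of radius $\rho$. It is nonincreasing, with values in $[0,m]$. Varying $\theta_*$ rotates all our vectors, so \eqref{meanG} gives
\[
\Av g_j\le C\delta^2+4\bigl(\bar D(4^j)-\bar D(4^{j+b})\bigr).
\]
Hence
\begin{equation}\label{gsum}
\sum_{0\le j<J}\Av g_j\le C\delta^2J+4bm .
\end{equation}

Consider the zeros $\zeta=s+it$ of the function $\zeta\mapsto R(x+i(v_j+ru)+\zeta w)$. By Green's formula, for almost every $x$,
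\begin{align*}
Z(x)&:=2\pi\sum_{\text{zeros}}\eta(s/K)\chi(t/K)\\
&=\iint\psi_{v_j+ru+tw}(x+sw)\;\Delta\bigl[\eta(s/K)\chi(t/K)\bigr]\,ds\,dt .
\end{align*}
We insert \eqref{poisson}, with $v=v_j$ and $v'=ru+tw$, and look at the three terms.
\begin{itemize}
\item By \eqref{fund}, the Poisson term contributes $-M_j\psi_{v_j}$.
\item Since $h(ru+tw)=\sqrt{r^2+t^2}+O(\epsilon r)$, the second term contributes
\[
K\int\frac{r^2\chi(t/K)}{(r^2+t^2)^{3/2}}\,dt+O(\epsilon r)=\delta+O(\delta^2).
\]
\item The last term contributes a function $Y$ with $\|Y\|_1\le Cg_j$.
\end{itemize}
Thus
\begin{equation}\label{Z}
Z=\delta+O(\delta^2)-M_j\psi_{v_j}+Y .
\end{equation}

On the other hand, $Z$ is very small for most $x$. Repeat the computation with $\chi$ replaced by a nonnegative bump equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, and take the mean over $x$. We find that the mean number of zeros in any rectangle $[s_0,s_0+K]\times[-K,K]$ is at most $C(\delta+g_j)$.

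So the set of $x$ for which there is a zero with $|s|\le K\delta^{-1/2}$ and $|t|\le K$ has measure at most $C(\delta+g_j)\delta^{-1/2}$. The remaining zeros contribute at most $C(\delta+g_j)\delta^{1/2}$ to $\E Z$, by the decay of $\eta$. Therefore $\langle Z/\delta\rangle\le C(\delta+g_j)\delta^{-1/2}$. Dividing \eqref{Z} by $\delta$, we obtain
\[
1\le C\delta^{1/2}+C\delta^{-1}g_j+\delta^{-1}\langle M_j\psi_{v_j}\rangle .
\]
It remains to average, sum over $j$, use \eqref{gsum}, and fix $\delta$ small.
\end{proof}

\subsection{Estimate for the return to the unit torus}
From now on $\delta$ is fixed. We apply $M_j$, which kills constants, to the terms of \eqref{iter}. Let $\Tu$ be the rectangle $|y\cdot w|\le K$, $|y\cdot u|\le K^2$.

Write $M_j=\sum_{\nu\ge0}2^{-\nu}M_{j,\nu}$, where $M_{j,\nu}(k)=2^\nu\varphi(2^\nu K|k|)M_j(k)$. In the variables $\xi_1=2^\nu K\,k\cdot w$ and $\xi_2=2^\nu K^2\,k\cdot u$, this symbol is
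\[
2|\xi_1|\;\hat\eta(2^{-\nu}\xi_1)\;\chi\bigl(\xi_2/(\delta\xi_1)\bigr)\;\varphi\Bigl(\sqrt{\xi_1^2+\xi_2^2/K^2}\Bigr).
\]
It is smooth and compactly supported, uniformly in $j$ and $\nu$. So the kernel of $M_{j,\nu}$ is a Schwartz bump adapted to $2^\nu\Tu$, of $L^1$ norm at most $C$. Summing over $\nu$, the kernel $\kappa$ of $M_j$ on $\R^2$ satisfies, for $\rho>0$,
\begin{equation}\label{kernel}
\int|\kappa|\le C,\qquad\int_{\R^2\setminus\rho\Tu}|\kappa|\le C/\rho,\qquad
\int|\kappa(\cdot+y)-\kappa|\le C\rho\quad(y\in\rho\Tu).
\end{equation}
We shall also use the following property of the symbol:
\begin{equation}\label{narrow}
\text{for each }k,\text{ the set of }\theta\text{ with }M_j(k)\ne0\text{ has measure at most }C/K .
\end{equation}

\begin{lemma}\label{lem:base}
We have $\Av\|M_j\psi_0\|_1\le CB_j$.
\end{lemma}

\begin{proof}
Let $f_\theta$ be the sign of the real function $M_{j,\nu}\psi_0$, and let $F=\Av M_{j,\nu}f_\theta$. Then $\Av\|M_{j,\nu}\psi_0\|_1=\E[\psi_0F]$ and $\|F\|_\infty\le C$. By \eqref{narrow} and the Cauchy--Schwarz inequality,
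\[
|\hat F(k)|^2\le CK^{-1}\Av|\hat f_\theta(k)|^2 ,
\]
so $\|F\|_2^2\le C/K$. Thus $F/(C2^{\nu/2})$ satisfies \eqref{adm} at the index $j+\nu$, and $\E[\psi_0F]\le C2^{\nu/2}A_{j+\nu}$. Multiply by $2^{-\nu}$ and sum.
\end{proof}

\begin{lemma}\label{lem:green}
We have
\[
\sum_{0\le\ell\le j<J}\Av\langle M_jQ_{\ell,j}G_\ell\rangle\le C(m+1)\log J .
\]
\end{lemma}

\begin{proof}
Fix $\ell$, and write $T=M_jQ_{\ell,j}$. The operator $Q_{\ell,j}$ averages over a random translation. The $u$ and $w$ components of this translation are Cauchy variables, with parameters at most $CK^2$ and $CK$. So the kernel of $T$ also satisfies \eqref{kernel}.

Let $L=\lceil7\log_2J\rceil$. For all $j\ge\ell$ put
\[
b_j=2^{j-\ell},\qquad X_j=P_{J^{-2}2^jw_\ell}\,P_{J^{-2}2^{j+\ell}u_\ell}\,G_\ell .
\]
Then $X_j\ge0$ and $\E X_j=\gamma_\ell$. The function $X_j$ depends only on $(\theta_*,\vartheta_\ell)$, and $X_{j+1}$ is an average of translates of $X_j$. Let $\mathcal B$ be the rectangle
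\[
|y\cdot w_\ell|\le J^{-2}K,\qquad|y\cdot u_\ell|\le J^{-2}K2^\ell .
\]
We have $\mathcal B\subseteq2J^{-2}\Tu$. Comparing Cauchy densities, we also have
\begin{equation}\label{harnack}
X_j(x+y)\le9X_j(x)\qquad(y\in\mathcal B).
\end{equation}
We split $G_\ell=(G_\ell-X_j)+X'+X''+X'''$, where
\[
X'=\min(X_j,2^{-L}b_j),\qquad X'''=\max(X_j-2^Lb_j,0),\qquad X''=X_j-X'-X''' .
\]

\emph{The smoothing error.} The function $X_j$ is the average of the translates of $G_\ell$ by vectors in $2J^{-2}(|s_1|+|s_2|)\Tu$, where $s_1,s_2$ are standard Cauchy variables. By the first and third bounds in \eqref{kernel},
\[
\|T(G_\ell-X_j)\|_1\le C\gamma_\ell/J .
\]

\emph{The low part.} Given $(\theta_*,\vartheta_\ell)$, the angle $\theta$ is uniform in an arc of length $2\pi2^{-\ell}/J$. By \eqref{narrow}, the conditional probability that $M_j(k)\neq0$ is at most $CJ/b_j$. By Parseval's identity, the conditional average of $\|TX'\|_2^2$ is therefore at most
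\[
CJb_j^{-1}\|X'\|_2^2\le CJ2^{-L}\gamma_\ell\le CJ^{-6}\gamma_\ell .
\]
So $\Av\|TX'\|_1\le CJ^{-3}(m+1)$, by \eqref{total}.

\emph{The high part.} Let $\Omega$ be the set of $x$ such that $X_j$ exceeds $2^Lb_j$ somewhere on $x+J\Tu$. The rectangle $J\Tu$ is covered by at most $CJ^2|\Tu|/|\mathcal B|=CJ^6b_j$ translates of $\mathcal B$. By \eqref{harnack} and Markov's inequality, $\Omega$ has measure at most
\[
CJ^6b_j\cdot\frac{9\gamma_\ell}{2^Lb_j}\le C\gamma_\ell/J .
\]
Outside $\Omega$, only the part of the kernel of $T$ outside $J\Tu$ contributes to $TX'''$. By the second bound in \eqref{kernel}, we conclude that $\langle TX'''\rangle\le C\gamma_\ell/J$.

\emph{The middle part.} We have $\|TX''\|_1\le C\,\E X''$. Put
\[
\Theta_j=\E\min(X_j,2^{-L}b_j)\in[0,\gamma_\ell].
\]
Since $X_{j+2L}$ is an average of translates of $X_j$, Jensen's inequality gives
\[
\E\min(X_j,2^Lb_j)\le\E\min(X_{j+2L},2^Lb_j)=\Theta_{j+2L}.
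\]
So $\E X''\le\Theta_{j+2L}-\Theta_j$. The sum of these differences over $\ell\le j<J$ is at most $2L\gamma_\ell$.

Adding the four estimates over $j$ and $\ell$, and using \eqref{total}, we get the lemma.
\end{proof}

\subsection{Conclusion}
The operator $Q_{-1,j}$ commutes with $M_j$ and is a contraction of $L^1$. So \eqref{iter} and Lemmas \ref{lem:far}, \ref{lem:base} and \ref{lem:green} give
\[
cJ\le C\sum_{0\le j<J}B_j+C(m+1)\log J .
\]
By Proposition \ref{prop:upper}, with $\tau$ a small enough constant, the first term on the right is at most $cJ/2+C\En$. This proves Theorem \ref{teo3}.\qed

\begin{remark}
The factor $\log J$, and with it the factor $\log\log n$ in Theorem \ref{teo1}, comes only from the middle part in Lemma \ref{lem:green}. We do not know whether it can be removed.
\end{remark}

\section{Energy of curves over a number field}\label{sec:hodge}

We use the arithmetic Hodge index theorem of Faltings and Hriljac in its adelic form \cite[Theorem 1.3]{YZ}: \emph{if $\overline N$ is an integrable adelic line bundle of degree $0$ on a smooth, geometrically connected projective curve over a number field, then $\overline N^2\le0$.} It extends to $\Q$-line bundles by homogeneity.

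\begin{prop}\label{prop:hodge}
Let $R$ be a $\frac1{100}$-round polynomial with coefficients in the ring of integers of a number field $\Bbbk$. Suppose that its absolutely irreducible factors all have the same Newton polygon, up to translation. Then
\[
\sum_{\sigma:\Bbbk\to\C}\En(\sigma R)\le C\sum_{\sigma:\Bbbk\to\C}m(\sigma R).
\]
\end{prop}

\begin{proof}
Enlarging $\Bbbk$, we may assume that it is totally complex and that the factors are defined over it. Let $\mathcal H$ be the sum of the logarithmic Mahler measures of $R$ at all the places of $\Bbbk$, weighted by the local degrees. At a finite place this measure is the logarithm of the Gauss norm, which is at most $0$. So $\mathcal H\le\sum_\sigma m(\sigma R)$.

Let $(p,p')$ be one of the pairs $(p_d,p_{d+6})$. Let $tp$ and $t'p'$, with $t,t'>0$, be primitive vectors of $\Lambda$. Let $\phi,\phi'$ be characters of $\C^2/\Lambda$ whose kernels are the images of $\C p$ and $\C p'$. Their degrees on the curve $R=0$ are lattice widths of the Newton polygon:
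\[
e=\frac{h(tp)+h(-tp)}{2\pi}=\frac t\pi,\qquad e'=\frac{t'}\pi .
\]
The isogeny $(\phi,\phi')$ has degree $I=tt'|\det(p,p')|/|\T|$, where $|\T|$ is the area of $\T$.

Let $\overline N$ and $\overline N'$ be the pull-backs of $\mathcal O(1)$, with its canonical metric, under $\phi$ and $\phi'$ to the smooth projective models of the components of the curve. We sum all intersection numbers over the components, with multiplicities. The curvature measures of $\overline N$ and $\overline N'$ at $\sigma$ are $e\mu_p$ and $e'\mu_{p'}$, formed for $\sigma R$. Moreover,
\begin{equation}\label{inter}
\overline N^2=\overline N'^2=0,\qquad\overline N\cdot\overline N'=I\mathcal H .
\end{equation}

The first two equalities follow from the projection formula. For the last, push the curve forward to $\mathbb P^1\times\mathbb P^1$ by $(\phi,\phi')$. The result is defined by the product of the $I$ translates of $R$ under the kernel, whose measure at each place is $I$ times that of $R$. All triple products of the two canonical bundles on $\mathbb P^1\times\mathbb P^1$ vanish. So the induction formula for heights expresses $\overline N\cdot\overline N'$ as the sum of these local measures; see \cite{Ma}.

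By the hypothesis on the factors, $\overline N/e-\overline N'/e'$ has degree $0$ on \emph{every} component. Multiply its metric at $\sigma$ by $\exp(-\Phi_\sigma)$, where the $\Phi_\sigma\in C_c^\infty(\T\times\R^2)$ are real and compatible with complex conjugation. The self-intersection increases by the sum over $\sigma$ of
\[
2\int\Phi_\sigma\,d(\mu_p-\mu_{p'})-\frac1{2\pi}\,\mathcal D(\Phi_\sigma),
\]
where $\mathcal D$ is the Dirichlet integral on the curve $\sigma R=0$. We have $\mathcal D(\Phi_\sigma)\le|\T|\int|\nabla\Phi_\sigma|^2dS$. The Hodge index theorem and \eqref{inter} now give
\[
\sum_\sigma\Bigl(2\int\Phi_\sigma\,d(\mu_p-\mu_{p'})-\frac{|\T|}{2\pi}\int|\nabla\Phi_\sigma|^2dS\Bigr)
\le\frac{2I\mathcal H}{ee'}=\frac{2\pi^2|\det(p,p')|}{|\T|}\,\mathcal H .
\]

The supremum of the term indexed by $\sigma$ is $2\pi/|\T|$ times the value of $\En(p,p')$ for $\sigma R$. Here real test functions suffice, and conjugate embeddings give the same value. So these values have sum at most $\pi|\det(p,p')|\mathcal H\le4\mathcal H$. Adding over $d$ completes the proof.
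\end{proof}

\section{Proof of Theorems \ref{teo1} and \ref{teo2}}\label{sec:final}

Suppose that $R$ is as in Proposition \ref{prop:hodge}, that it is $8^{-J}$-round, and that its nonzero coefficients are rational integers times roots of unity. Then Theorem \ref{teo3} applies to every $\sigma R$. Averaging over $\sigma$ and using Proposition \ref{prop:hodge}, we get for large $J$
\begin{equation}\label{key}
\frac1{[\Bbbk:\Q]}\sum_\sigma m(\sigma R)\ge c\,\frac J{\log J}-1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{teo2}]
The absolutely irreducible factors of $R$ are Galois conjugate, up to scalars and monomials. So they have the same Newton polygon. Apply \eqref{key} with $\Bbbk=\Q$ and $J=\lfloor\log_8(1/\epsilon)\rfloor$.
\end{proof}

For Theorem \ref{teo1} we need a round projection of the Newton polytope.

\begin{lemma}\label{lem:proj}
Let $\Pi\subset\R^n$ be a polytope of dimension $n\ge10$, and let $q=\lfloor n/2\rfloor-1$. There is a linear map $\R^n\to\R^2$ which takes $\Pi$ to a polygon whose support function satisfies \eqref{round} with $\epsilon=2/q$.
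\end{lemma}

\begin{proof}
Identify a subspace of $\R^n$ with $\C^{q+1}$. For a unit vector $y\in\C^{q+1}$, the function
\[
h_y(\theta)=\max_{a\in\Pi}a\cdot(e^{i\theta}y)
\]
is the support function of the image of $\Pi$ under $a\mapsto(a\cdot y,\,a\cdot iy)$. Multiplying $y$ by $e^{i\alpha}$ multiplies the Fourier coefficient $\hat h_y(l)$ by $e^{il\alpha}$.

Suppose that $(\hat h_y(1),\dots,\hat h_y(q))$ never vanishes. Normalizing it, we get a continuous map $S^{2q+1}\to S^{2q-1}$ which is equivariant for free actions of a cyclic group of prime order larger than $q$. No such map exists, by Dold's form of the Borsuk--Ulam theorem \cite{Dold}. So for some $y$ we have $\hat h_y(l)=0$ for $1\le|l|\le q$.

By convexity $h_y+h_y''$ is a positive measure. Hence $|\hat h_y(l)|\le\hat h_y(0)/(l^2-1)$ for $|l|\ge2$, and $\hat h_y(0)>0$ because the polygon is not a point. Therefore
\[
\bigl|h_y/\hat h_y(0)-1\bigr|\le\sum_{|l|>q}\frac1{l^2-1}\le\frac2q .
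\]
It remains to divide the map by $\hat h_y(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo1}]
After a monomial change of variables and division by a monomial, $R$ has exactly $n$ variables. Apply Lemma \ref{lem:proj} to its Newton polytope. Perturb the resulting map so that it has rational entries, is injective on the support of $R$, and still gives \eqref{round} with $\epsilon=3/q$.

Its kernel meets $\Z^n$ in a direct summand of rank $n-2$. So in suitable monomial coordinates $R=R(s,t,y)$, with $y=(y_1,\dots,y_{n-2})$, and the map forgets the exponents of $y$. Each nonzero coefficient of $R$, as a polynomial in $s$ and $t$, is an integer times a monomial in $y$. Thus for every torsion point $\zeta$ the polynomial $R_\zeta=R(s,t,\zeta)$ is $3/q$-round, and its nonzero coefficients are integers times roots of unity.

By Gauss's lemma, $R$ is irreducible over the field $\Q(y)$. Its absolutely irreducible factors over this field are therefore conjugate, and have the same Newton polygon. By the Bertini--Noether theorem \cite[Proposition 9.4.3]{FJ}, there is a nonzero $U\in\Z[y]$ with the following property. Whenever $U(\zeta)\neq0$, these factors specialize to absolutely irreducible factors of $R_\zeta$, with unchanged supports.

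Take for the coordinates of $\zeta$ roots of unity of distinct large prime orders. Then $U(\zeta)\ne0$, and the conjugates of $\zeta$ become equidistributed in the unit torus as the primes grow. The function $y\mapsto m(R_y)$ is upper semicontinuous on that torus, and its mean is $m(R)$. So, if the primes are large enough, the average of $m(\sigma R_\zeta)$ over the embeddings of $\Q(\zeta)$ is at most $m(R)+1$.

Now apply \eqref{key} to $R_\zeta$, with $J=\lfloor\log_8(q/3)\rfloor$. We get $m(R)\ge cJ/\log J-2$, which proves the theorem for $n\ge n_0$.
\end{proof}

\end{document}
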